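\documentclass[11pt,letterpaper]{article}

\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{tikz}
\usepackage[colorlinks=true,linkcolor=blue!55!black,citecolor=blue!55!black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Rcal}{\mathcal R}
\newcommand{\Fcal}{\mathcal F}
\newcommand{\Pcal}{\mathcal P}
\newcommand{\Hcal}{\mathcal H}
\newcommand{\Qcal}{\mathcal Q}
\newcommand{\Ccal}{\mathcal C}
\newcommand{\Tcal}{\mathcal T}
\DeclareMathOperator{\LP}{LP}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\row}{row}

\title{Constant Bounds on the Packing--Piercing Gap for Rectangles}
\author{Claude}
\date{Autonomous unpublished manuscript}

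\begin{document}
\maketitle

\begin{abstract}
Let $\nu$ and $\tau$ denote the packing and piercing numbers of a finite family of axis-parallel rectangles. Wegner's conjecture $\tau\le 2\nu-1$ was recently refuted by families for which both $\tau/\nu$ and the integrality gap of the clique-LP approach $5/2$. We raise this lower bound to $31/7>4.42$ for both quantities.

We then show that both are bounded by absolute constants. The clique-LP has constant integrality gap even with weights, which gives a randomized constant-factor approximation for maximum weight independent set of rectangles. Combined with a lemma of Rao, Eom and Kim, this yields $\tau=O(\nu)$ and answers a question of Gy\'arf\'as and Lehel from 1985. We also prove that a family with clique number $\omega$ in which no rectangle contains another is $O(\omega)$-colorable.
\end{abstract}

\section{Introduction}
Let $\Rcal$ be a finite family of axis-parallel rectangles. Its packing number $\nu(\Rcal)$ is the maximum number of pairwise disjoint members, and its piercing number $\tau(\Rcal)$ is the least size of a point set meeting every member. Between them lies the value $\LP(\Rcal)$ of the clique relaxation of the packing problem:
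\[
  \nu(\Rcal)\le \LP(\Rcal)\le \tau(\Rcal).
\]
Wegner~\cite{Weg} conjectured that $\tau\le 2\nu-1$. Gy\'arf\'as and Lehel~\cite{GL} asked whether $\tau/\nu$ is bounded by any constant.

Fon-Der-Flaass and Kostochka~\cite{FK} found a family with $\tau/\nu=5/3$, and Correa, Feuilloley, P\'erez-Lantero and Soto~\cite{CFPS} reported families with ratio tending to $2$. Ajwani, Gajjala, Raman and Ray~\cite{AGRR} disproved Wegner's conjecture. They composed horizontal and vertical copies of a gadget called a package, and obtained triangle-free families with $\LP/\nu\ge 5/2-\varepsilon$. Bal~\cite{Bal} reached the same limit $5/2$ by iterating such a composition. This was the best lower bound known for either $\LP/\nu$ or $\tau/\nu$.

In the other direction, K\'arolyi~\cite{Kar} proved $\tau=O(\nu\log\nu)$. Correa et al.~\cite{CFPS} improved this to $O(\nu(\log\log\nu)^2)$ using the $\varepsilon$-nets of Aronov, Ezra and Sharir~\cite{AES}. Recently Rao, Eom and Kim~\cite{REK} obtained $O(\nu\log\log\nu\,\log\log\log\nu)$, by showing how a bound on $\LP/\nu$ transfers to a bound on $\tau/\LP$. For boxes in dimension three and higher, Tomon~\cite{Tom} showed that $\tau/\nu$ is unbounded.

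Computing $\nu$ is the maximum independent set of rectangles problem (MISR). For $n$ rectangles, Chalermsook and Chuzhoy~\cite{CC} rounded the clique-LP within a factor $O(\log\log n)$, and Chalermsook and Walczak~\cite{CW} did the same for the weighted problem. Mitchell~\cite{Mit} and G\'alvez et al.~\cite{Gal} gave constant-factor approximations for unweighted MISR. Their algorithms use dynamic programming and do not bound the integrality gap.

The integrality gap is tied to coloring. Asplund and Gr\"unbaum~\cite{AG} proved that rectangle families with clique number $\omega$ are $O(\omega^2)$-colorable, and the question whether $O(\omega)$ colors suffice goes back to their paper. The best general bound is $O(\omega\log\omega)$~\cite{CW}.

\subsection{Our contribution}

We first improve the constant $5/2$ of~\cite{AGRR,Bal}.

\begin{theorem}\label{thm:lower}
For every $\varepsilon>0$ there is a nonempty family $\Rcal$ of axis-parallel rectangles with
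\[
  \tau(\Rcal)\ge\LP(\Rcal)\ge\Bigl(\frac{31}{7}-\varepsilon\Bigr)\nu(\Rcal).
\]
\end{theorem}

These families have large cliques. This is necessary, since the gap is at most $3$ on triangle-free families~\cite{AGRR}. We replace the two directions of the grid in~\cite{AGRR} by many layers of different aspect ratios. Rectangles that merely touch within a layer then constrain independent sets, while costing the LP almost nothing.

Our main results show that Theorem~\ref{thm:lower} is optimal up to the value of the constant.

\begin{theorem}[Constant integrality gap]\label{thm:gap}
There is an absolute constant $C$ with the following property. For every finite family $\Rcal$ of axis-parallel rectangles and all weights $w:\Rcal\to\mathbb R_{\ge0}$, some independent set has weight at least $\LP_w(\Rcal)/C$, where $\LP_w$ is the value of the weighted clique-LP. A randomized polynomial-time algorithm achieves this weight in expectation.
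\end{theorem}

\begin{theorem}[Linear piercing]\label{thm:piercing}
There is an absolute constant $C'$ such that every finite family $\Rcal$ of axis-parallel rectangles satisfies $\tau(\Rcal)\le C'\nu(\Rcal)$.
\end{theorem}

The passage from Theorem~\ref{thm:gap} to Theorem~\ref{thm:piercing} is due to Rao, Eom and Kim~\cite{REK}; the new ingredient is Theorem~\ref{thm:gap}. We include a proof of their lemma to keep the paper self-contained.

The proof of Theorem~\ref{thm:gap} builds on two ideas from the work of Chalermsook~\cite{Cha} and Chalermsook and Walczak~\cite{CW}. One is to assign levels by means of cliques, as Kierstead and Trotter~\cite{KT} did for intervals. The other is that rectangles meeting large cliques of similar level cross each other only sparsely, as certified by a few marked points in each rectangle. In~\cite{CW}, each of the $\log\omega$ scales of clique size receives a separate palette. We make all scales share the same colors, by giving every rectangle a list whose length is determined by a fixed-point rule. The same lists give a coloring result.

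\begin{theorem}[Chromatic number]\label{thm:coloring}
Every finite family of axis-parallel rectangles with clique number $\omega$ in which no rectangle contains another can be properly colored with $O(\omega)$ colors.
\end{theorem}

\paragraph{Paper organization.}
Section~\ref{sec:prelim} sets up the LP and the types of intersections. Section~\ref{sec:lower} proves Theorem~\ref{thm:lower} and is independent of what follows. Section~\ref{sec:upper} constructs the lists and proves Theorem~\ref{thm:gap}. Sections~\ref{sec:piercing} and~\ref{sec:coloring} deduce Theorems~\ref{thm:piercing} and~\ref{thm:coloring}. Section~\ref{sec:conclusion} describes what remains open.

\section{Preliminaries}\label{sec:prelim}

Rectangles are closed and axis-parallel, and families are finite. The projections of $R$ on the two axes are $I_x(R)$ and $I_y(R)$. A \emph{clique} is a pairwise intersecting subfamily, and an \emph{independent set} is a pairwise disjoint one. Every clique has a common point.

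Let $P$ consist of one common point for each maximal clique of $\Rcal$. The weighted clique-LP and its dual are
\begin{equation}\label{eq:lp}
\begin{aligned}
 \LP_w(\Rcal)&=\max\Bigl\{\sum_{R} w(R)x_R:\ x\ge0,\ \sum_{R\ni p}x_R\le1\text{ for all }p\in P\Bigr\}\\
 &=\min\Bigl\{\sum_{p} y_p:\ y\ge0,\ \sum_{p\in P\cap R}y_p\ge w(R)\text{ for all }R\in\Rcal\Bigr\}.
\end{aligned}
\end{equation}
We write $\LP(\Rcal)$ when $w\equiv1$. If the clique number is at most $\omega$, then the solution $x\equiv1/\omega$ shows that $\LP(\Rcal)\ge|\Rcal|/\omega$.

A family is in \emph{general position} if its members have nonempty interior and no two sides lie on one line. Any multiset of rectangles can be brought into general position by enlarging its members slightly. This can be done without changing the intersection graph or the incidences with a given finite point set, and without creating a containment between two rectangles that had none.

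Two intersecting intervals are \emph{staggered} if neither contains the other. In general position, two intersecting rectangles are related in exactly one of the following ways.
\begin{itemize}
\item \emph{Containment:} one contains the other.
\item \emph{Crossing:} they can be named $T$ and $F$ so that $I_x(T)\subset I_x(F)$ and $I_y(F)\subset I_y(T)$. We write $T\prec F$, and call $T$ a \emph{predecessor} of $F$ and $F$ a \emph{successor} of $T$. This relation is a strict partial order.
\item \emph{Poke:} the projections are staggered on one axis and nested on the other. We say that the rectangle with the smaller of the two nested projections \emph{pokes} the other one.
\item \emph{Corner:} the projections are staggered on both axes. Each rectangle then contains a corner of the other.
\end{itemize}

\section{Instances with integrality gap approaching $31/7$}\label{sec:lower}

A \emph{template} is a nonempty family of rectangles with integer vertices and with nonempty, pairwise disjoint interiors. Members of a template may touch, and touching rectangles are not independent. We show that every template $\Hcal$ yields families with gap approaching $|\Hcal|/\nu(\Hcal)$. Four squares around a common corner already give gap $4-\varepsilon$.

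The intermediate object is a variant of the packages of~\cite{AGRR}. As in~\cite{Bal}, it controls independent sets in both directions. Divide the square $[0,g]^2$ into $g$ unit columns, and also into $g$ unit rows. A family $I$ \emph{uses} a column or row if some member of $I$ meets its interior. Let $\col(I)$ and $\row(I)$ be the numbers of columns and rows used.

\begin{definition}
A \emph{$(g,\beta)$-package} is a template $\Pcal$ contained in the open square $(0,g)^2$ such that every independent set $I\subseteq\Pcal$ satisfies $|I|\le\beta\min\{\col(I),\row(I)\}$. Its \emph{ratio} is $|\Pcal|/(\beta g)$.
\end{definition}

\begin{theorem}[Stacking]\label{thm:stack}
For every $(g,\beta)$-package $\Pcal$ and every integer $M\ge1$, there is a family $\Fcal$ of $Mg^{M-1}|\Pcal|$ rectangles with clique number at most $M+3$ and $\nu(\Fcal)\le\beta g^M$. Consequently,
\[
 \frac{\LP(\Fcal)}{\nu(\Fcal)}\ge\frac{M}{M+3}\cdot\frac{|\Pcal|}{\beta g}.
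\]
\end{theorem}

\begin{proof}
For $0\le i\le M$, let $\Tcal_i$ be the grid tiling of $[0,g^M]^2$ by $g^M$ tiles of width $g^i$ and height $g^{M-i}$. For $1\le i\le M$, tile the same square by $g^{M-1}$ \emph{containers} of width $g^i$ and height $g^{M-i+1}$. Each such container is a union of $g$ tiles of $\Tcal_{i-1}$, its columns, and also of $g$ tiles of $\Tcal_i$, its rows. Place a copy of $\Pcal$ in each container by scaling $[0,g]^2$ onto it. These copies form \emph{layer} $i$, and $\Fcal$ is the union of the $M$ layers.

We first bound the number of rectangles containing a point $p=(x,y)$. If $x$ lies on a column boundary of layer $i$, then it lies on a container boundary of every earlier layer, so no rectangle of an earlier layer contains $p$. Hence at most one of the layers covering $p$ has $x$ on a column boundary. Similarly, at most one of them has $y$ on a row boundary. A layer covers $p$ at most once if $p$ is on neither kind of boundary, at most twice if it is on one kind, and at most four times if it is on both. So $p$ lies in at most $M+3$ rectangles.

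Now let $I\subseteq\Fcal$ be independent. Let $u_i$ count the tiles of $\Tcal_i$ whose interior meets a member of $I$ from one of the layers $1,\dots,i$. Thus $u_0=0$ and $u_M\le g^M$. Fix a container $\Omega$ of layer $i$, and let $I_\Omega$ be the part of $I$ in its copy of $\Pcal$. We claim that $\Omega$ contributes at least $\min\{\col(I_\Omega),\row(I_\Omega)\}$ to $u_i-u_{i-1}$.

If no member of $I$ from an earlier layer meets the interior of $\Omega$, then $\Omega$ contributes $0$ to $u_{i-1}$ and at least $\row(I_\Omega)$ to $u_i$. Otherwise, note that each such member runs through one column of $\Omega$ from bottom to top. It meets every row, so $\Omega$ contributes $g$ to $u_i$. Its column is not used by $I_\Omega$, because a member of $I_\Omega$ using that column would span it horizontally. So $\Omega$ contributes at most $g-\col(I_\Omega)$ to $u_{i-1}$. The claim follows in both cases.

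Summing over all containers of all layers gives $|I|\le\beta u_M\le\beta g^M$.
\end{proof}

\paragraph{Package construction.}
We fill a square with copies of a template at many different scales.

\begin{proposition}\label{prop:package}
For every template $\Hcal$ and every $\varepsilon>0$, there is a package with ratio at least $|\Hcal|/\nu(\Hcal)-\varepsilon$.
\end{proposition}

\begin{proof}
Translate $\Hcal$ into $(0,q)^2$ for some integer $q$. Fix a positive integer $S$, and put $G=\sum_{s=1}^S q^{2s}$ and $g=Gq^S$. Divide $[0,g]^2$ into a $G\times G$ array of squares of side $q^S$. The square in position $(i,j)$ lies on the \emph{diagonal} $i-j\bmod G$. For each $s=1,\dots,S$, take $q^{2s}$ of the diagonals, using each diagonal once, and cut their squares into \emph{$s$-boxes} of side $q^s$.

For every $s$ there are $N=Gq^{2S}$ of the $s$-boxes. Call $[jq^s,(j+1)q^s]\subseteq[0,g]$, with $j$ an integer, an \emph{$s$-interval}. Every $s$-interval is the $x$-projection of the same number of $s$-boxes, and likewise for $y$. Put a copy of $\Hcal$ scaled by $q^{s-1}$ in each $s$-box. The result is a template $\Pcal$ in $(0,g)^2$ with $SN|\Hcal|$ members.

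Let $I\subseteq\Pcal$ be independent. Call an $s$-interval \emph{full} if $I$ uses all its columns, and let $f_s$ be the fraction of $s$-intervals that are full. Then $\col(I)/g=f_0\ge f_1\ge\dots\ge f_S$. If an $s$-box contains a member of $I$, its projection contains a full $(s-1)$-interval. The fraction of $s$-intervals containing a full $(s-1)$-interval is at most $f_s+q(f_{s-1}-f_s)$. Each box contains at most $\nu(\Hcal)$ members of $I$, so
\[
 |I|\le N\nu(\Hcal)\sum_{s=1}^S\bigl(f_s+q(f_{s-1}-f_s)\bigr)\le (S+q)N\nu(\Hcal)\,\frac{\col(I)}{g}.
\]
The same bound holds for rows. Thus $\Pcal$ is a package with ratio $\frac{S}{S+q}\cdot\frac{|\Hcal|}{\nu(\Hcal)}$, and it suffices to take $S$ large.
\end{proof}

\begin{figure}[htbp]
\centering
\begin{tikzpicture}[x=1.3cm,y=1cm,line width=0.7pt]
 \draw[fill=gray!25] (0,0) rectangle (1,4);   \node at (0.5,2) {$E$};
 \draw[fill=blue!15] (1,2) rectangle (2,3);   \node at (1.5,2.5) {$A$};
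 \draw[fill=blue!15] (1,1) rectangle (2,2);   \node at (1.5,1.5) {$B$};
 \draw[fill=blue!15] (2,2) rectangle (3,4);   \node at (2.5,3) {$A'$};
 \draw[fill=blue!15] (2,0) rectangle (3,2);   \node at (2.5,1) {$B'$};
 \foreach \y in {0,3}{
  \draw[fill=orange!30] (1,\y) rectangle (2,\y+1);
  \draw (1.5,\y)--(1.5,\y+1);
  \draw (1,\y+0.5)--(2,\y+0.5);
 }
\end{tikzpicture}
\caption{A template with $13$ rectangles and $\nu=3$. Replacing each group of four small rectangles by a rotated copy of the whole figure gives $31$ rectangles with $\nu\le7$.}
\label{fig:template}
\end{figure}

\begin{proposition}\label{prop:template}
There is a template $\Hcal$ with $|\Hcal|=31$ and $\nu(\Hcal)\le7$.
\end{proposition}

\begin{proof}
An \emph{$(n,k)$-block} is a family of $n$ interior-disjoint rectangles inside a bounding rectangle, such that its packing number is at most $k$ and the members avoiding both vertical sides of the bounding rectangle have packing number at most $k-1$. Given such a block, take
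\begin{gather*}
 A=[1,2]\times[2,3],\qquad A'=[2,3]\times[2,4],\qquad E=[0,1]\times[0,4],\\
 B=[1,2]\times[1,2],\qquad B'=[2,3]\times[0,2],
\end{gather*}
and scale one copy of the block onto each of $[1,2]\times[3,4]$ and $[1,2]\times[0,1]$; see Figure~\ref{fig:template}.

The rectangles $A,A',B,B'$ share the point $(2,2)$, and $E$ touches $A$ and $B$. So an independent set contains at most one of these five rectangles, or exactly the pair $\{E,A'\}$, or exactly the pair $\{E,B'\}$. Each of the two pairs covers both vertical sides of one copy of the block. The new family therefore has $2n+5$ members and packing number at most $2k+1$.

The four quadrants of a square form a $(4,1)$-block. From it we get $13$ rectangles in $[0,3]\times[0,4]$ with packing number at most $3$. Six of them avoid both horizontal sides, and these are pierced by the points $(3/2,1)$ and $(3/2,3)$. After a rotation by $90^\circ$ the $13$ rectangles thus form a $(13,3)$-block. A second application gives $31$ rectangles with packing number at most $7$. All coordinates are rational, so scaling produces a template.
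\end{proof}

Theorem~\ref{thm:lower} follows from Propositions~\ref{prop:template} and~\ref{prop:package} and Theorem~\ref{thm:stack} with $M$ large.

\section{A constant upper bound on the integrality gap}\label{sec:upper}

Until the proof of Theorem~\ref{thm:gap} at the end of this section, $\Fcal$ is a family in general position with clique number at most $\omega$.

We give each rectangle a \emph{window}, an interval of admissible colors inside a range of length $O(\omega)$. The aim is to orient the conflicts between rectangles with overlapping windows so that each out-degree is at most a constant times the length of the window. We start from levels that separate crossing rectangles. A rectangle that pokes a large clique of nearby level needs a longer window. We can afford this because its nearby predecessors, or its nearby successors, must end inside part of the same clique, which makes their crossings sparse.

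\subsection{Levels}

\begin{lemma}\label{lem:levels}
There is a function $t:\Fcal\to\{1,\dots,4\omega\}$ with the following properties.
\begin{enumerate}[label=\textup{(L\arabic*)}]
\item If $T\prec F$, then $t(T)<t(F)$.
\item If a nonempty clique $\Qcal$ consists only of predecessors of $R$, or only of successors of $R$, then $|t(Q)-t(R)|\ge|\Qcal|/2$ for some $Q\in\Qcal$.
\item For every $R$ and every integer $d\ge0$, at most $2d+1$ rectangles $Q\supsetneq R$ have $|t(Q)-t(R)|\le d$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $h(R)$ be the largest size of a clique of predecessors of $R$, and define $h'(R)$ likewise with successors. Put $t_0=\omega+h-h'$, so that $1\le t_0<2\omega$. Along $\prec$, the function $h$ strictly increases and $h'$ strictly decreases. Hence $t_0$ satisfies (L1).

To check (L2) for $t_0$, let $\Qcal$ be a clique of predecessors of $R$, and let $x_0$ be the abscissa of a common point of $\Qcal$. For each $Q\in\Qcal$, fix a clique $\Ccal_Q$ of $h(Q)$ predecessors of $Q$, and let $x_Q$ be the abscissa of a common point of $\Ccal_Q\cup\{Q\}$. By reflection, we may assume that $\Qcal'=\{Q\in\Qcal:x_Q\ge x_0\}$ contains at least half of $\Qcal$. Among the $\prec$-minimal members of $\Qcal'$, choose $Q$ with $x_Q$ smallest.

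Every $Q'\in\Qcal'$ has a minimal member $Q''\preceq Q'$ in $\Qcal'$, and so
\[
 x_Q\in[x_0,x_{Q''}]\subseteq I_x(Q'')\subseteq I_x(Q').
\]
Thus all members of $\Ccal_Q\cup\Qcal'$ contain the segment $\{x_Q\}\times I_y(R)$, and all are predecessors of $R$. Since $Q$ is minimal, $\Ccal_Q$ and $\Qcal'$ are disjoint. Therefore $h(R)\ge h(Q)+|\Qcal|/2$, which gives $t_0(R)-t_0(Q)\ge|\Qcal|/2$. The case of successors follows by exchanging the axes.

We now stretch $t_0$ to obtain (L3). Call an integer $s$ \emph{crowded} for a finite multiset $A$ of integers if, for some integer $d\ge0$, the interval $[s-d,s+d]$ contains more than $2d+1$ elements of $A$. A minimal cover of the crowded integers by such intervals covers no integer more than twice. So at most $2|A|$ integers are crowded.

Define $t$ in order of decreasing height. For $x\in I_x(R)$, let $A(R,x)$ be the multiset of values $t(Q)$ over all $Q$ with $x\in I_x(Q)$ and $I_y(Q)\supsetneq I_y(R)$. These rectangles form a clique, so $|A(R,x)|\le\omega$. Let $s(R,x)$ be the $t_0(R)$-th smallest positive integer that is not crowded for $A(R,x)$, and set
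\[
 t(R)=\max_{x\in I_x(R)}s(R,x)\le 4\omega.
\]
Every rectangle properly containing $R$ contributes to $A(R,x)$ for all $x$, and $t(R)$ is not crowded for a maximizing $x$. This gives (L3).

Finally, suppose $T\prec F$ and $t(T)=s(T,x)$. Then $A(T,x)\subseteq A(F,x)$, so every integer crowded for $A(T,x)$ is crowded for $A(F,x)$. Hence $t(F)-t(T)\ge t_0(F)-t_0(T)$, and $t$ inherits (L1) and (L2) from $t_0$.
\end{proof}

We call $t(R)$ the \emph{level} of $R$.

\subsection{Anchors and windows}

Set $K=128$. A \emph{scale} is a power of two $\delta\ge1$. For an interval $J\subseteq I_x(R)$, we say that $Q$ \emph{caps $R$ over $J$} if $J\subseteq I_x(Q)$ and the intervals $I_y(Q)$ and $I_y(R)$ are staggered. Such a $Q$ contains the part over $J$ of exactly one horizontal side of $R$. Also, exactly one horizontal side of $Q$ has its height in $I_y(R)$.

We will define integers $a(R)<t(R)<b(R)$ for all $R$. Given these, the \emph{reach} of $Q$ is the interval
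\[
 Z(Q)=\Bigl[\frac{t(Q)+3a(Q)}4,\ \frac{t(Q)+3b(Q)}4\Bigr],
\]
which contains $t(Q)$. We say that $Q$ is \emph{$\delta$-near $R$} if $t(R)$ is within distance $\delta$ of $Z(Q)$.

\begin{definition}\label{def:anchor}
Let $\delta$ be a scale. The pair $(R,\delta)$ is a \emph{lower anchor} if some $x_0\in I_x(R)$, called a \emph{cut}, divides $I_x(R)$ into two closed intervals over each of which $R$ is capped by at least $K\delta$ rectangles that are $\delta$-near $R$. Its \emph{start} is the unique odd multiple of $\delta$ in $(t(R)-3\delta,\ t(R)-\delta]$.

An \emph{upper anchor} is defined by the same condition with the two axes exchanged. Its \emph{end} is the unique odd multiple of $\delta$ in $[t(R)+\delta,\ t(R)+3\delta)$.
\end{definition}

We require $a$ and $b$ to satisfy
\begin{equation}\label{eq:ab}
\begin{aligned}
 a(T)&=\min\bigl(\{t(T)-1\}\cup\{\text{starts of lower anchors $(R,\delta)$ with $T\preceq R$}\}\bigr),\\
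 b(F)&=\max\bigl(\{t(F)+1\}\cup\{\text{ends of upper anchors $(R,\delta)$ with $R\preceq F$}\}\bigr).
\end{aligned}
\end{equation}
The anchors themselves depend on $a$ and $b$, but a solution exists. Begin with $a=t-1$ and $b=t+1$, and repeatedly recompute the anchors and then $a$ and $b$. Adding anchors only enlarges reaches, and enlarging reaches only adds anchors. The rectangles capping $R$ over a fixed interval form at most two cliques, so every anchor has $K\delta\le2\omega$. There are thus finitely many possible anchors, and the process stops at a solution of~\eqref{eq:ab}. We fix this solution.

The \emph{radius} of $R$ is $r(R)=\max\{t(R)-a(R),\,b(R)-t(R)\}$. It satisfies $1\le r(R)\le\omega$. Two consequences of~\eqref{eq:ab} will be used repeatedly:
\begin{enumerate}[label=(A\arabic*)]
\item If $T\prec F$, then $a(T)\le a(F)$ and $b(T)\le b(F)$.
\item If $\delta>r(R)$, then $(R,\delta)$ is not an anchor of either kind.
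\end{enumerate}

Call $R$ \emph{low} if $r(R)=t(R)-a(R)$, and \emph{high} otherwise; this is the \emph{type} of $R$. The \emph{window} $W(R)$ is the closed interval of length $r(R)/5$ centered at $t(R)-r(R)/2$ if $R$ is low, and at $t(R)+r(R)/2$ if $R$ is high. Every point of $W(R)$ is within $\frac35r(R)$ of $t(R)$. Moreover, $W(R)\subseteq Z(R)$ and $W(R)\subseteq[-\omega,5\omega]$.

The first lemma bounds the size of cliques with short, nearby windows.

\begin{lemma}\label{lem:shallow}
Let $\ell\ge1$, and let $U$ be an interval of length at most $\ell$. Every point lies in at most $78K\ell$ rectangles $Q$ with $r(Q)\le\ell$ and $W(Q)\cap U\ne\emptyset$.
\end{lemma}

\begin{proof}
Let $\Qcal$ be the set of such rectangles containing a point $(x_0,y_0)$, and choose a scale with $3\ell\le\delta<6\ell$. The levels in $\Qcal$ differ by at most $\ell+\frac65\ell\le\delta$, so all members of $\Qcal$ are $\delta$-near each other. By (A2), none of them forms an anchor with $\delta$.

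Fix $R\in\Qcal$. By (L3), at most $3\delta$ other members of $\Qcal$ contain $R$. By (L2), at most $2\delta$ members are predecessors of $R$. If $R$ pokes $Q$ and their $y$-projections are staggered, then $Q$ caps $R$ over all of $I_x(R)$. There are fewer than $K\delta$ such members, as otherwise $(R,\delta)$ would be a lower anchor. Using upper anchors in the same way, we see that $R$ pokes fewer than $2K\delta$ members in total.

A member having a corner intersection with $R$ extends beyond $R$ either to the right or to the left. Accordingly, it caps $R$ over the part of $I_x(R)$ to the right or to the left of $x_0$. Since $x_0$ is not a cut for $(R,\delta)$, one of these two groups has fewer than $K\delta$ members. By reflection, we may assume that the right group is small for every $R$ in a subfamily $\Qcal'$ with $|\Qcal'|\ge|\Qcal|/2$.

Every pair in $\Qcal'$ has now been counted at one of its two members. Hence $\binom{|\Qcal'|}{2}\le(3K+5)\delta\,|\Qcal'|$, and
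\[
 |\Qcal|\le4(3K+5)\delta+2\le13K\delta<78K\ell.\qedhere
\]
\end{proof}

The second lemma shows that crossings between rectangles with overlapping windows are sparse.

\begin{lemma}\label{lem:cross}
One can mark at most $32K+1$ points in each rectangle so that the following holds. If $T\prec F$ have the same type and $W(T)\cap W(F)\ne\emptyset$, then $\frac23\le r(T)/r(F)\le\frac32$, and one of $T,F$ contains a marked point of the other.
\end{lemma}

\begin{proof}
We treat low rectangles. The argument for high rectangles is obtained by exchanging the axes and replacing $(a,t,b)$ by $(-b,-t,-a)$, which reverses $\prec$ and preserves (L1) and (L2).

\medskip\noindent\emph{The marks.}
For each low $F$ with $r(F)\ge2$, equation~\eqref{eq:ab} provides a lower anchor $(R,\delta)$ with $F\preceq R$ and start $a(F)$. Fix one such anchor and a cut $x_0$ for it. If $x_0\in I_x(F)$, mark a point of $F$ with abscissa $x_0$.

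Call a scale $\delta$ \emph{relevant} for a low rectangle $T$ if $r(T)<\frac92\delta$ and $[a(T),t(T)]$ contains an odd multiple of $\delta$. Odd multiples of two scales $\delta<\delta'$ differ by at least $\delta$. So at most one relevant scale exceeds $r(T)$. At most three scales lie in $(\frac29r(T),r(T)]$, so at most four are relevant.

For a relevant $\delta$, let $\Ccal(T,\delta)$ be the set of rectangles that are $8\delta$-near $T$ and cap $T$ over all of $I_x(T)$. By (A2), the pair $(T,8\delta)$ is not an anchor, so $|\Ccal(T,\delta)|<8K\delta$. Each member has exactly one horizontal side with height in $I_y(T)$. Sort these heights, and mark a point of $T$ at every $\delta$-th one. Each rectangle receives at most $4\cdot8K+1$ marks in total.

\medskip\noindent\emph{The radii are comparable.}
Let $T\prec F$ be low with intersecting windows. Put $\Delta_t=t(F)-t(T)\ge1$ and $\Delta_a=a(F)-a(T)\ge0$. The centers of the windows differ by $(\Delta_t+\Delta_a)/2$, so
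\[
 |r(F)-r(T)|=|\Delta_t-\Delta_a|\le\Delta_t+\Delta_a\le\frac{r(F)+r(T)}{5}.
\]
This gives the bound on $r(T)/r(F)$, and then $\Delta_t\le r(F)/2$. In particular $r(F)\ge2$. Let $(R,\delta)$ and $x_0$ be the anchor and cut fixed for $F$. Then
\begin{equation}\label{eq:close}
 t(R)-3\delta<a(F)<t(T)<t(F)\le t(R),\qquad r(T)\le\tfrac32r(F)<\tfrac92\delta.
\end{equation}
The number $a(F)$ is an odd multiple of $\delta$ in $[a(T),t(T)]$, so $\delta$ is relevant for $T$.

\medskip\noindent\emph{Finding a marked point.}
If $x_0\in I_x(T)$, then $T$ contains the point of $F$ marked at abscissa $x_0$. Otherwise $I_x(T)$ lies in one of the two parts of $I_x(R)$. Then at least $K\delta$ rectangles that are $\delta$-near $R$ cap $R$ over $I_x(T)$. At least half of them meet the same horizontal side of $R$ over $I_x(T)$, and these form a clique $\Qcal$ with $|\Qcal|\ge64\delta$.

Each $Q\in\Qcal$ has $I_x(T)\subset I_x(Q)$, and has a horizontal side with height in $I_y(R)\subseteq I_y(F)\subset I_y(T)$. Hence either $T\prec Q$, or $Q$ caps $T$ over $I_x(T)$.

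Suppose that $T\prec Q$. Since $Q$ is $\delta$-near $R$, \eqref{eq:close} gives
\[
 t(Q)+3a(Q)\le4\bigl(t(R)+\delta\bigr)<4t(T)+16\delta.
\]
By (A1) and~\eqref{eq:close}, we also have $a(Q)\ge a(T)>t(T)-\frac92\delta$. Together with (L1), these inequalities give $0<t(Q)-t(T)<30\delta$. By (L2), fewer than $60\delta$ members of $\Qcal$ are successors of $T$.

So at least $\delta$ members of $\Qcal$ cap $T$ over $I_x(T)$. Their reaches are within $4\delta$ of $t(T)$, so they belong to $\Ccal(T,\delta)$. The interval $I_y(F)$ therefore contains at least $\delta$ of the sorted heights for $(T,\delta)$. These are consecutive in the sorted order, so one of them carries a marked point of $T$. That point lies in $F$, because $I_x(T)\subset I_x(F)$.
\end{proof}

\subsection{Lists and rounding}

Let $\Gamma$ be the graph on $\Fcal$ in which two rectangles are adjacent if they intersect, neither contains the other, they have the same type, and their windows intersect.

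\begin{proposition}\label{prop:orient}
There is an absolute integer constant $C_0\ge78K$ and an orientation of $\Gamma$ in which each $R$ has out-degree at most $C_0r(R)$.
\end{proposition}

\begin{proof}
Orient a poke away from the poking rectangle. If $\delta$ is the scale with $r(R)<\delta\le2r(R)$, then every neighbor $Q$ of $R$ is $\delta$-near $R$, since $W(Q)\subseteq Z(Q)$ meets $W(R)$. By (A2), $R$ pokes fewer than $2K\delta\le4Kr(R)$ of its neighbors.

Orient a corner intersection toward the rectangle of smaller radius, breaking ties arbitrarily. Each resulting out-neighbor of $R$ contains one of the four corners of $R$. By Lemma~\ref{lem:shallow} with $U=W(R)$ and $\ell=r(R)$, there are at most $312Kr(R)$ of them.

Orient a crossing from $R$ to $Q$ so that $Q$ contains a marked point of $R$, as Lemma~\ref{lem:cross} allows. Then $r(Q)\le\frac32r(R)$. By Lemma~\ref{lem:shallow} with $\ell=\frac32r(R)$, there are at most $(32K+1)\cdot117Kr(R)$ such out-neighbors.
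\end{proof}

A \emph{color} is a pair consisting of a type and a multiple of $1/(25C_0)$ in $[-\omega,5\omega]$. There are at most $C_1\omega$ colors, where $C_1=302C_0$. The \emph{list} $L(R)$ consists of the colors whose type is that of $R$ and whose number lies in $W(R)$. Then
\begin{equation}\label{eq:list}
 |L(R)|\ge4C_0r(R).
\end{equation}
If two intersecting rectangles have a color in common in their lists, then either one contains the other or they are adjacent in $\Gamma$.

\begin{proposition}\label{prop:cover}
There is a random independent set $I\subseteq\Fcal$ such that every point lying in $d$ members of $\Fcal$ is covered by $I$ with probability at least $d/(2C_1\omega)$.
\end{proposition}

\begin{proof}
Let each $R$ choose a color from $L(R)$ uniformly and independently. Say that $R$ \emph{survives} if none of its out-neighbors chooses the same color. By Proposition~\ref{prop:orient} and~\eqref{eq:list}, this fails with probability at most $1/4$. Any two survivors of the same color are disjoint or nested. So the inclusion-maximal survivors of a given color form an independent set, which has the same union as all survivors of that color. Let $I$ be this set for a uniformly random color.

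Fix a point $p$, and order the $d$ rectangles containing it by nondecreasing radius. Call one of them \emph{fresh} if no earlier one chooses its color. By Lemma~\ref{lem:shallow}, at most $78Kr(R)\le C_0r(R)$ earlier rectangles have windows meeting $W(R)$. So $R$ fails to be fresh with probability at most $1/4$.

The expected number of fresh survivors containing $p$ is therefore at least $d/2$. They have distinct colors, and $I$ covers $p$ whenever one of these colors is selected.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Let $n=|\Rcal|$, and let $x$ and $y$ be optimal solutions of~\eqref{eq:lp}. By complementary slackness, $\sum_{p\in P\cap R}y_p=w(R)$ whenever $x_R>0$, and $\sum_{R\ni p}x_R=1$ whenever $y_p>0$.

Take $\lfloor2nx_R\rfloor$ copies of each $R$, and enlarge them to a family $\Fcal$ in general position with the same intersections and the same incidences with $P$. The clique number of $\Fcal$ is at most $\omega=2n$, and each $p$ with $y_p>0$ lies in at least $n$ members of $\Fcal$. The set $I$ of Proposition~\ref{prop:cover} corresponds to an independent set of $\Rcal$ within the support of $x$. Its expected weight is
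\[
 \mathbb E\sum_{R\in I}\ \sum_{p\in P\cap R}y_p=\sum_{p\in P}y_p\Pr[I\text{ covers }p]\ge\frac{\LP_w(\Rcal)}{4C_1}.
\]
The family $\Fcal$ has at most $2n^2$ members. Its levels, anchors, marks and orientation are computable in polynomial time directly from their definitions.
\end{proof}

\section{Piercing with $O(\nu)$ points}\label{sec:piercing}

The next lemma is a qualitative form of a result of Rao, Eom and Kim~\cite[Section~3]{REK}. Its key step, encoding disjoint rectangles by a sweep, is their idea. We combine it with the double sampling argument of Haussler and Welzl~\cite{HW}.

\begin{lemma}[Rao, Eom and Kim]\label{lem:rek}
For every $\eta\in(0,1)$ there is a constant $c$ with the following property. For every nonempty family $\Rcal$, there is a set of at most $c\LP(\Rcal)$ points such that the members of $\Rcal$ missing this set have packing number less than $\eta\LP(\Rcal)$.
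\end{lemma}

\begin{proof}
Let $\lambda=\LP(\Rcal)\ge1$. Normalizing an optimal dual solution of~\eqref{eq:lp} gives a probability measure $\mu$ on $P$ with $\mu(R)\ge1/\lambda$ for all $R\in\Rcal$. Choose $c_0\ge8$ so that $(6ec_0/\eta)^4\,2^{-c_0/2}<1/2$. Put $n=\lceil\eta\lambda\rceil$ and $k=\lceil c_0\lambda\rceil$. Then $4n\le2k$ and $k/n\le2c_0/\eta$.

We first count \emph{traces} on a set $X$ of at most $2k$ points, meaning intersections of $X$ with a union of at most $n$ pairwise disjoint rectangles. Without changing the trace, we may assume that each rectangle is the bounding box of at most four points of $X$. List these at most $4n$ points in lexicographic order. A rectangle is \emph{active} at a listed point $p$ if its first point precedes $p$ and its last point does not. All active rectangles meet the vertical line through $p$, so their $y$-projections are disjoint.

Consequently there are three possibilities for $p$. It is the first point of its rectangle, or it belongs to the active rectangle whose first point is nearest in height weakly below $p$, or to the one whose first point is nearest in height above $p$. Label $p$ by the case that occurs and by whether it is the last point of its rectangle. The labeled points determine the rectangles. So the number of traces is at most
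\[
 \sum_{j\le4n}\binom{2k}{j}6^j\le\Bigl(\frac{3ek}{n}\Bigr)^{4n}\le\Bigl(\frac{6ec_0}{\eta}\Bigr)^{4n}.
\]

Now draw $p_1,\dots,p_k,p'_1,\dots,p'_k$ independently from $\mu$. Let $\mathcal E$ be the event that some $n$ pairwise disjoint members of $\Rcal$ avoid all the $p_i$. Let $\mathcal E'$ be the event that some union of $n$ pairwise disjoint rectangles avoids all the $p_i$ and contains $p'_i$ for at least $c_0n/2$ indices $i$. A union witnessing $\mathcal E$ has measure at least $n/\lambda$. The number of points $p'_i$ in it is thus binomial with mean at least $c_0n\ge8$, and Chebyshev's inequality gives $\Pr[\mathcal E']\ge\Pr[\mathcal E]/2$.

Condition on the unordered pairs $\{p_i,p'_i\}$, and order each pair at random. A fixed trace on these points witnesses $\mathcal E'$ with probability at most $2^{-c_0n/2}$. Hence
\[
 \Pr[\mathcal E]\le2\Bigl(\frac{6ec_0}{\eta}\Bigr)^{4n}2^{-c_0n/2}<1.
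\]
So some set of at most $k\le2c_0\lambda$ points leaves packing number at most $n-1<\eta\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:piercing}]
Apply Lemma~\ref{lem:rek} with $\eta=1/(2C)$, where $C\ge1$ is the constant of Theorem~\ref{thm:gap}. The unpierced subfamily $\Rcal'$ satisfies
\[
 \LP(\Rcal')\le C\nu(\Rcal')<\LP(\Rcal)/2.
\]
Repeat with $\Rcal'$. A nonempty family has LP value at least $1$, so the process ends with all rectangles pierced. The number of points used is at most $c\LP(\Rcal)(1+\frac12+\frac14+\cdots)\le2cC\,\nu(\Rcal)$.
\end{proof}

\begin{corollary}
For every finite planar point set $X$ and every $\varepsilon\in(0,1]$, some set of $O(1/\varepsilon)$ points meets every rectangle that contains at least $\varepsilon|X|$ points of $X$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:piercing} to the bounding boxes of the subsets of $X$ of size at least $\varepsilon|X|$. This family has $\nu\le1/\varepsilon$.
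\end{proof}

By contrast, if the points must be chosen from $X$, then $\Omega(\varepsilon^{-1}\log\log\varepsilon^{-1})$ of them may be needed~\cite{PT}.

\section{Coloring families without containments}\label{sec:coloring}

\begin{proof}[Proof of Theorem~\ref{thm:coloring}]
Bring the family into general position without creating containments, and construct the oriented graph $\Gamma$ and the lists of Section~\ref{sec:upper}. Every nonempty induced subgraph of $\Gamma$ has a vertex $R$ whose in-degree is at most its out-degree. By Proposition~\ref{prop:orient} and~\eqref{eq:list}, its degree in the subgraph is at most $2C_0r(R)<|L(R)|$. Removing $R$ and applying induction, we can color $\Gamma$ properly from the lists.

Since there are no containments, two intersecting rectangles of the same color would be adjacent in $\Gamma$. So this is a proper coloring of the family, and it uses at most $C_1\omega$ colors.
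\end{proof}

\section{Conclusion and open problems}\label{sec:conclusion}

The suprema of $\LP/\nu$ and $\tau/\nu$ over rectangle families are both finite and at least $31/7$. We have not determined their values. The upper bounds are large: our proof gives $C<10^{11}$ in Theorem~\ref{thm:gap}, and we made no attempt to optimize it. We close with three questions.
\begin{itemize}
\item What are the two suprema? Any template with $|\Hcal|/\nu(\Hcal)>31/7$ would improve the lower bound for both.
\item Does Theorem~\ref{thm:coloring} hold when containments are allowed? By LP duality, Theorem~\ref{thm:gap} bounds the fractional chromatic number of every rectangle family by $C\omega$. Our argument does not give the integral bound.
\item What is the integrality gap for triangle-free families? Our results leave the range from $5/2$ to $3$ established in~\cite{AGRR} unchanged.
\end{itemize}

\end{document}
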